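\documentclass[11pt,reqno]{amsart}
\usepackage[margin=32mm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{exmp}[thm]{Example}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\CC}{\mathbb C}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\DD}{\mathbb D}
\newcommand{\HH}{\mathbb H}
\newcommand{\TT}{\mathbb T}
\newcommand{\EE}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\OO}{\mathcal O}
\newcommand{\A}{\mathcal A}
\newcommand{\F}{\mathcal F}
\newcommand{\Sch}{\mathcal S}
\newcommand{\bL}{\mathbf L}
\newcommand{\bD}{\mathbf D}
\newcommand{\del}{\partial}
\DeclareMathOperator{\capa}{cap}

\begin{document}
\title[Unitarizing measures for the Virasoro algebra]{Unitarizing measures for the Virasoro algebra\\ and the barrier at central charge 25}
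\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the pairs $(c,h)$ for which the Kirillov--Yuriev representation of the Virasoro algebra has a unitarizing probability measure, in the sense of Airault and Malliavin. Such a measure exists if and only if $c\geq 25$ and $48h\geq c+11-\sqrt{(c-1)(c-25)}$, and it is then unique.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction and overview}
This paper identifies the Verma modules over the Virasoro algebra whose inner product is given by integration over the big cell. We begin with the model case of $\mathfrak{sl}_2$.

\subsection{}
The operators
\[ L_1=\del_x,\qquad L_0=x\del_x+h,\qquad L_{-1}=x^2\del_x+2hx \]
make $\CC[x]$ a contragredient Verma module over $\mathfrak{sl}_2$. For every $h>0$ it has an inner product with $L_n^*=L_{-n}$, in which
\[ \|x^n\|^2=\frac{n!}{2h(2h+1)\cdots(2h+n-1)}. \]
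This is the inner product of $L^2(\mu)$, for some probability measure $\mu$ on $\CC$, exactly when $h\geq\frac12$. For $h>\frac12$ the measure is proportional to $(1-|x|^2)^{2h-2}d^2x$ on the unit disc, and for $h=\frac12$ it is uniform on the circle. So the existence of a measure is stronger than unitarity. It singles out the holomorphic discrete series and its limit.

\subsection{}
For the Virasoro algebra the big cell is the group $U$ of formal series
\[ f(z)=z+a_2z^2+a_3z^3+\cdots . \]
It contains the class $\Sch$ of normalized univalent functions on the disc, and hence, by conformal welding, $\mathrm{Diff}(S^1)/S^1$. Kirillov and Yuriev \cite{KY88} realized the contragredient Verma module of central charge $c$ and weight $h$ by first order differential operators $L_n$ on $\OO=\CC[a_2,a_3,\dots]$. A probability measure $\mu$ is called \emph{unitarizing} if $L_n$ and $L_{-n}$ are adjoint on $\OO\subset L^2(\mu)$. The problem of finding such measures was formulated by Airault and Malliavin \cite{AM01}.

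We solve it for all $c$ and $h$ (Theorem \ref{main}). A unitarizing measure exists if and only if
\begin{equation}\label{range}
 c\geq25\qquad\text{and}\qquad h\geq h_*(c):=\frac{c+11-\sqrt{(c-1)(c-25)}}{48}.
\end{equation}
The threshold $h_*$ decreases from $\frac34$ at $c=25$ to the $\mathfrak{sl}_2$ value $\frac12$ as $c\to\infty$. In particular, the Verma modules with $1<c<25$ and $h>0$ are all unitary, but none of them has a unitarizing measure.

\subsection{}
The problem has a long history. Pickrell \cite{Pic00} proposed a general theory of such measures for Kac--Moody groups and the Virasoro group; for loop groups see also the recent work \cite{Bav26}. Airault, Malliavin and Thalmaier \cite{AMT02} found the obstruction, coming from the M\"obius group, that excludes $h=0$. Kontsevich and Suhov \cite{KS07} related the problem to conformally covariant measures on loops, which Zhan \cite{Zha21} constructed from SLE. Integration by parts formulas for Zhan's measure were proved by Baverez and Jego \cite{BJ24} and by Gordina, Qian and Wang \cite{GQW24}. They lead to indefinite forms at central charge $c_{\mathrm m}\leq1$.

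Closest to the present paper is \cite{BJ25}; see also \cite{FS25}. There the welding homeomorphism of the SLE loop is shown to be quasi-invariant, with central charge $26-c_{\mathrm m}$. The existence half of our theorem is a version of that fact, and we derive it from known properties of the SLE loop. Our main contribution is the converse, that no unitarizing measure exists outside the range \eqref{range}. To our knowledge neither inequality in \eqref{range} was previously known to be necessary.

\subsection{}
Our setup has a parallel in a different subject. To construct a Feigin--Frenkel homomorphism for double loop algebras, Young \cite{You21} lets an affine algebra act by polynomial vector fields on a pro-unipotent group, whose coordinate ring is a contragredient Verma module. He then adds a second copy of this action, twisted by the Cartan involution. After doubling, the anomalies, which are traces of derivatives of vector fields, reduce to finite sums.

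We double the Kirillov--Yuriev realization in the same way, and read the second copy as the complex conjugate of the first. The resulting operators $\bL_n=L_n-\bar L_{-n}$ are those of the integration by parts formula in \cite{AM01}. A unitarizing measure is then a positive invariant functional for the doubled action.

This description serves both halves of the proof. For existence, the motion of a loop in the plane is a finite combination of doubled vector fields, and the shift $c_{\mathrm m}\mapsto26-c_{\mathrm m}$ is a finite trace. For nonexistence, the invariant functional is unique, and we compute it by expressing the two copies in terms of dual free fields. The result is an exact formula for a large family of exponential moments of any unitarizing measure.

\subsection{}
These moments first show that $f$ is almost surely univalent. They then let us count small discs in $f(\DD)$.

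Write $c=1+6Q^2$. Near a typical boundary point, consider the roughly $e^n$ disjoint hyperbolic discs of fixed radius at distance $n$ from a base point. We show that each of them, with probability at least $e^{-Q^2n/4-o(n)}$, has an image of spherical area at least $e^{-o(n)}$. The images are disjoint, so $Q\geq2$, that is, $c\geq25$.

For $c\geq25$ a similar count produces the exponent $2h_*$, which is the dimension of SLE. M\"obius covariance bounds this exponent by $2h$. The argument is modelled on Sullivan's bound on the dimension of a conformal density \cite{Sul79}.

\subsection{}
Two comments are in order. First, the inequality $c\geq25$ is a form of the barrier $c_{\mathrm m}\leq1$ of two-dimensional quantum gravity \cite{KPZ88,Dup00}. Its proof also shows that for $0\leq Q<2$ no independent random conformal map carries the whole-plane Gaussian free field to the free boundary one (Theorem \ref{barrier} and Remark \ref{gff}).

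Second, we work throughout on the big cell $U$. We do not treat the variant of the problem for the vacuum module, on the quotient of $\mathrm{Diff}(S^1)$ by the M\"obius group.

\subsection{}
Section \ref{sec:real} recalls the realization and Section \ref{sec:double} doubles it. In Section \ref{sec:free} we compute the invariant functional and state the main results. Theorem \ref{barrier} is proved in Section \ref{sec:barrier}, and Theorem \ref{main} in Sections \ref{sec:nec} and \ref{sec:ex}. One direct calculation is left to Appendix \ref{app}.

\section{Realization of the Virasoro algebra on the big cell}\label{sec:real}

\subsection{Notation}
We write $\DD$, $\TT$ and $\HH$ for the unit disc, the unit circle and the upper half-plane. The Schwarzian derivative is $\{f,z\}$, and
\[ f[z,w]:=\frac{f(z)-f(w)}{z-w},\qquad f[z,z]:=f'(z). \]
We give $U\cong\CC^{\mathbb N}$ the product topology, in which $\Sch$ is compact. We use Koebe's theorems freely \cite{Pom75}. The algebra $\OO$ is graded by $\deg a_{n+1}=n$. The parameters $c$ and $h$ are real.

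\subsection{The operators $L_n$}
For $n\in\ZZ$ there is a unique Laurent polynomial $R_n$ over $\OO$, of degree at most one, such that
\[ D_nf:=z^{n+1}f'-R_n(f) \]
is $O(z^2)$. Taking coefficients defines a derivation $D_n$ of $\OO$. One has $R_n=0$ for $n>0$, $R_0(w)=w$, and
\begin{equation}\label{R}
R_{-1}(w)=1+2a_2w,\qquad R_{-2}(w)=w^{-1}+3a_2+(4a_3-a_2^2)w .
\end{equation}
The Neretin polynomials $N_k$ are defined by $\sum_{k}N_kz^k=h(zf'/f)^2+\frac c{12}z^2\{f,z\}$. Thus $N_k=0$ for $k<0$, and
\[ N_0=h,\qquad N_1=2ha_2,\qquad N_2=h(4a_3-a_2^2)+\tfrac c2(a_3-a_2^2). \]
By \cite{KY88,AN08}, the operators $L_n:=D_n+N_{-n}$ satisfy
\[ [L_m,L_n]=(m-n)L_{m+n}+\tfrac c{12}(m^3-m)\delta_{m+n,0}. \]
Call this module $\OO_{c,h}$. On it, $L_0=h+\deg$.

\begin{lem}\label{socle}
Every nonzero submodule of $\OO_{c,h}$ contains $1$.
\end{lem}
\begin{proof}
A submodule is graded, and its lowest component is killed by every
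\[ L_n=\frac{\del}{\del a_{n+1}}+\sum_{k\geq2}ka_k\frac{\del}{\del a_{k+n}},\qquad n>0. \]
If a polynomial depends on $a_{n+1}$ and on no later variable, $L_n$ does not kill it.
\end{proof}

\subsection{Definite pairs}
The module $\OO_{c,h}$ has the graded dimensions of the Verma module. So one is irreducible if and only if the other is, and they are then isomorphic. Call $(c,h)$ \emph{definite} if $\OO_{c,h}$ is irreducible and its contravariant Hermitian form is positive definite. In that case let $\|\cdot\|_{c,h}$ be the norm, with $\|1\|_{c,h}=1$.

We use two standard facts \cite{KR87,FQS86}. Every definite pair has $c\geq1$ and $h>0$. Conversely, $(c,h)$ is definite if $c>1$ and $h>0$, or if $c=1$ and $0<h<\frac14$.

\begin{lem}\label{contract}
Suppose $(c_1,h_1)$, $(c_2,h_2)$ and their sum $(c,h)$ are definite. Then $\|P\|_{c,h}\leq\|P\|_{c_1,h_1}$ for all $P\in\OO$.
\end{lem}
\begin{proof}
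Multiplication $\OO_{c_1,h_1}\otimes\OO_{c_2,h_2}\to\OO_{c,h}$ is a module map, because $N_k$ is linear in $(c,h)$. It is isometric on the submodule generated by $1\otimes1$. It sends the orthogonal complement of that submodule to a submodule without constants, which is zero by Lemma \ref{socle}. So it is a contraction. Apply it to $P\otimes1$.
\end{proof}

\section{Doubling and unitarizing measures}\label{sec:double}

\subsection{The doubled action}
Let $\A:=\CC[a_n,\bar a_n]_{n\geq2}$, and let $\tau$ be the $\CC$-linear automorphism of $\A$ exchanging $a_n$ and $\bar a_n$. The operators $L_n$ and $D_n$ act on $\A$ through the variables $a_k$. The Cartan involution sends $L_n$ to $-L_{-n}$. In a form analogous to \cite[\S3]{You21}, we set
\[ \bL_n:=L_n-\tau L_{-n}\tau,\qquad \bD_n:=D_n-\tau D_{-n}\tau . \]
The central terms cancel, so $[\bL_m,\bL_n]=(m-n)\bL_{m+n}$.

A linear functional on $\A$ is \emph{invariant} if it kills the image of every $\bL_n$. It is enough to check this for $n=\pm1,\pm2$. Invariant functionals are the same as contravariant pairings of $\OO_{c,h}$ with itself. So if $(c,h)$ is definite, there is exactly one invariant functional $\langle\cdot\rangle$ with $\langle1\rangle=1$, and $\langle P\bar P\rangle=\|P\|_{c,h}^2$ for $P\in\OO$.

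\subsection{Unitarizing measures}
A Borel probability measure $\mu$ on $U$ is \emph{unitarizing} for $(c,h)$ if $\OO\subset L^2(\mu)$ and
\[ \int (L_nP_1)\,\overline{P_2}\,d\mu=\int P_1\,\overline{L_{-n}P_2}\,d\mu,\qquad P_1,P_2\in\OO,\quad n\in\ZZ. \]
Equivalently, $\mu$ defines an invariant functional on $\A$. For measures carried by $\Sch$ the integrability condition is automatic.

\begin{lem}\label{definite}
If a unitarizing measure exists, then $(c,h)$ is definite and
\begin{equation}\label{low}
16h^2+(2c+10)h\geq c .
\end{equation}
\end{lem}
\begin{proof}
Consider the $L^2$ form on $\OO$. Its radical is a submodule not containing $1$. So is the orthogonal complement of the submodule generated by $1$. Both vanish by Lemma \ref{socle}, and therefore $(c,h)$ is definite.

From $L_{-1}1=2ha_2$ we get $\|a_2\|^2=1/(2h)$. The vectors $L_{-2}1$ and $L_{-1}^21$ have Gram matrix
$\left(\begin{smallmatrix}4h+c/2&6h\\6h&8h^2+4h\end{smallmatrix}\right)$,
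and their inner products with $a_2^2$ are $0$ and $2$. Hence
\[ \|a_2^2\|^2=\frac{8h+c}{h\,\bigl(16h^2+(2c-10)h+c\bigr)}. \]
Now \eqref{low} is the inequality $\int|a_2|^4d\mu\geq(\int|a_2|^2d\mu)^2$.
\end{proof}

\section{Free fields and main results}\label{sec:free}

\subsection{The generating function}
For $c\geq1$ write
\[ c=1+6Q^2,\qquad h=\tfrac14Q^2-p^2, \]
where $Q\geq0$ and $p$ is real or imaginary. Let $\lambda_1,\lambda_2,\dots$ be variables and put $\lambda_0:=Q/2-p$. We regard $\lambda$ as the linear functional on power series with $\lambda(z^k)=\lambda_k$. Let
\[ g(z,w):=\log f[z,w]=\sum_{j,k\geq0}g_{jk}z^jw^k \]
be the generating series of the Grunsky coefficients. Define
\[ \Psi^p_\lambda:=\exp\bigl(-(\lambda\otimes\lambda)(g)+Q\,\lambda(\log f')\bigr)\in\OO[[\lambda_1,\lambda_2,\dots]]. \]
If $\lambda_k$ is given weight $k$, the coefficient of a monomial of weight $n$ has degree $n$. The next lemma is the Feigin--Fuchs realization \cite{FF90} in these coordinates. We write $\del_k=\del/\del\lambda_k$.

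\begin{lem}\label{fock}
For $n=1,2$ one has $L_{\pm n}\Psi^p_\lambda=\F^p_{\pm n}\Psi^p_\lambda$, where
\begin{align*}
\F^p_n&:=\sum_{k\geq1}k\lambda_{k+n}\del_k+(Qn+2p)\lambda_n-\sum_{0<j<n}\lambda_j\lambda_{n-j},\\
\F^p_{-n}&:=\sum_{k\geq1}(k+n)\lambda_k\del_{k+n}+\frac n2(Qn-2p)\del_n-\frac14\sum_{0<j<n}j(n-j)\del_j\del_{n-j}.
\end{align*}
\end{lem}
\begin{proof} See Appendix \ref{app}. \end{proof}

\subsection{The invariant functional}
Let $\lambda'$ be a second set of variables, with derivatives $\del'_k$, and put
\[ E(\lambda,\lambda'):=\exp\Bigl(2\sum_{k\geq1}\lambda_k\lambda'_k/k\Bigr). \]

\begin{prop}\label{pairing}
Let $(c,h)$ be definite and let $p'=\pm p$. Then $\langle\Psi^p_\lambda\cdot\tau\Psi^{p'}_{\lambda'}\rangle=EZ$. Here $Z$ is the unique formal series with constant term $1$ that is killed, for $n=1,2$, by
\begin{multline}\label{ward}
\sum_{k\geq1}k\lambda_{k+n}\del_k-\sum_{k\geq1}(k+n)\lambda'_k\del'_{k+n}+2(p+p')\lambda_n-\frac n2(Qn-2p')\del'_n\\
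+\sum_{0<j<n}\Bigl(j\lambda_{n-j}\del'_j+\frac{j(n-j)}4\del'_j\del'_{n-j}\Bigr)
\end{multline}
and by the operators obtained from these by exchanging $(\lambda,p)$ with $(\lambda',p')$. In particular, $Z=1$ when $p'=-p$.
\end{prop}
\begin{proof}
By Lemma \ref{fock}, the coefficients of $\Psi^p_\lambda$ span a nonzero submodule, so they span $\OO$. Counting them degree by degree shows that they form a basis. The same holds for $p'$. Hence evaluation on $\Psi^p_\lambda\cdot\tau\Psi^{p'}_{\lambda'}$ is a bijection from linear functionals on $\A$ to formal series in $\lambda,\lambda'$.

By Lemma \ref{fock} again, the invariant functionals correspond to the series killed by $\F_n^p(\lambda)-\F_{-n}^{p'}(\lambda')$ for $n=\pm1,\pm2$. Conjugation by $E$ replaces $\del_k$ by $\del_k+2\lambda'_k/k$ and $\del'_k$ by $\del'_k+2\lambda_k/k$. This gives \eqref{ward}.
\end{proof}

\subsection{Univalence and uniqueness}

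\begin{prop}\label{support}
A unitarizing measure is carried by $\Sch$. It is determined by $(c,h)$, and it is invariant under the rotations $f(z)\mapsto e^{-i\theta}f(e^{i\theta}z)$.
\end{prop}
\begin{proof}
If $c\leq2$, put $(c_1,h_1)=(c,h)$; here \eqref{low} gives $h>\frac1{24}$. If $c>2$, put $c_1=1$ and choose $0<h_1<\min(h,\frac14)$. In both cases $(c_1,h_1)$ is definite, $h_1>(c_1-1)/24$, and $\|\cdot\|_{c,h}\leq\|\cdot\|_{c_1,h_1}$, the last by Lemma \ref{contract}.

In this proof, let $Q$, $p$ and $\Psi$ refer to $(c_1,h_1)$. Then $p$ is imaginary and nonzero, so the complex conjugate of $\Psi^p_\lambda$ is $\tau\Psi^{-p}_{\bar\lambda}$. Give the $\lambda_k$ complex values, finitely many of them nonzero. The homogeneous components of $\Psi^p_\lambda$ sum to it pointwise on $U$, and they are orthogonal in $L^2(\mu)$. By Proposition \ref{pairing} and Fatou's lemma,
\[ \int|\Psi^p_\lambda|^2d\mu\leq\exp\Bigl(2\sum_{k\geq1}|\lambda_k|^2/k\Bigr). \]
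Replace $\lambda_k$ by $m\lambda_k$ for $k\geq1$, divide by the right side, and let $m\to\infty$. Fatou's lemma gives, almost surely,
\[ -\operatorname{Re}\sum_{j,k\geq1}g_{jk}\lambda_j\lambda_k\leq\sum_{k\geq1}|\lambda_k|^2/k . \]
By taking a countable dense set, these Grunsky inequalities hold for all $\lambda$ at once. So the $g_{jk}$ with $j,k\geq1$ are bounded, and
\[ G(z,w):=\sum_{j,k\geq1}g_{jk}z^jw^k=g(z,w)-\log\frac{f(z)}z-\log\frac{f(w)}w \]
converges on $\DD^2$.

The coefficient of $\lambda_k$ in $\Psi^p_\lambda$ is the coefficient of $z^k$ in
\[ Q\log f'-2\lambda_0\log(f/z)=Q\,G(z,z)+(Q+2p)\log(f/z). \]
Its squared norm is at most $2/k$, so this series also converges on $\DD$ almost surely. Since $Q+2p\neq0$, so does $\log(f/z)$. Thus $f$ is holomorphic on $\DD$ and $f[z,w]=e^{g(z,w)}$ never vanishes, that is, $f\in\Sch$.

By the Stone--Weierstrass theorem, $\A$ is dense in $C(\Sch)$. So $\mu$ is determined by $\langle\cdot\rangle$. That functional is rotation invariant, since it kills the image of $\bL_0$.
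\end{proof}

\subsection{Point charges}\label{sec:points}
Let $t_j\in\RR$ and $\zeta_j\in\DD$ be finite families, and put $\lambda_k=\sum_jt_j\zeta_j^k$ for $k\geq1$. For $f\in\Sch$ we then have
\begin{equation}\label{points}
\log\Psi^p_\lambda=-\sum_{j,k}t_jt_kg(\zeta_j,\zeta_k)+Q\sum_jt_j\log f'(\zeta_j)-2\Bigl(\lambda_0-\sum_jt_j\Bigr)Y,
\end{equation}
where $Y:=\sum_jt_j\log(f(\zeta_j)/\zeta_j)$. This is holomorphic in the $\zeta_j$ and locally bounded, uniformly on $\Sch$. So for a unitarizing measure $\mu$, the integral $\int\Psi^p_\lambda\cdot\tau\Psi^{p'}_{\bar\lambda}\,d\mu$ is real-analytic in the $\zeta_j$. Its Taylor series at the origin is given by Proposition \ref{pairing}. In particular
\begin{equation}\label{exact}
\int\Psi^p_\lambda\cdot\tau\Psi^{-p}_{\bar\lambda}\,d\mu=\prod_{j,k}|1-\zeta_j\bar\zeta_k|^{-2t_jt_k}.
\end{equation}

\subsection{Main results}
For $c\geq25$ write $Q=b+b^{-1}$ with $0<b\leq1$. The threshold in \eqref{range} is then
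\[ h_*(c)=\frac12+\frac{b^2}4=\frac b2\Bigl(Q-\frac b2\Bigr). \]

\begin{thm}\label{main}
A unitarizing measure for $(c,h)\in\RR^2$ exists if and only if $c\geq25$ and $h\geq h_*(c)$. It is unique and is carried by $\Sch$.

For $c>25$ and $h>h_*(c)$ it is proportional to $(\capa f(\DD))^{2-2h}\,\nu_1(df)$. Here $\capa$ is logarithmic capacity, and $\nu_1$ is the law of the normalized interior Riemann map of the $\mathrm{SLE}_{4b^2}$ loop.
\end{thm}
\begin{proof}
Uniqueness and the statement about $\Sch$ are Proposition \ref{support}. Necessity is proved in Section \ref{sec:nec} and existence in Section \ref{sec:ex}.
\end{proof}

The bound on $c$ rests on the following statement, which does not mention the Virasoro algebra.

\begin{thm}\label{barrier}
Let $Q\geq0$ and let $F:\HH\to\CC$ be a random univalent function. Suppose that
\begin{equation}\label{zip}
\EE\Bigl[\,\prod_{j,k}\bigl|F[z_j,z_k]\bigr|^{-2t_jt_k}\prod_j|F'(z_j)|^{2Qt_j}\Bigr]=\prod_{j,k}|z_j-\bar z_k|^{-2t_jt_k}
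\end{equation}
for all finite families $z_j\in\HH$ and $t_j\in\RR$ with $\sum_jt_j=0$. Then $Q\geq2$.
\end{thm}
\begin{proof} See Section \ref{sec:barrier}. \end{proof}

\begin{rem}\label{gff}
Let $\Gamma$ be a whole-plane Gaussian free field independent of $F$. Suppose that $\Gamma\circ F+Q\log|F'|$ is a free boundary field on $\HH$, modulo constants. Taking Laplace transforms of averages over small circles gives \eqref{zip}. For $Q\geq2$, couplings of this kind underlie Sheffield's quantum zipper \cite{She16}. Theorem \ref{barrier} shows that there are none for $Q<2$.
\end{rem}

\section{Proof of Theorem \ref{barrier}}\label{sec:barrier}
Since $\sum t_j=0$, the integrand in \eqref{zip} is unchanged by affine maps of the target. So we may assume $F(i)=0$ and $F'(i)=1$.

\subsection{The case $Q=0$}
Replacing $t_j$ by $\sqrt2\,t_j$ squares both the integrand and the right side of \eqref{zip}. So the integrand has variance zero. Take charges $1$ and $-1$ at $z$ and $i$. Almost surely, for all $z$,
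\[ |F'(z)|\,\bigl|F[z,i]\bigr|^{-2}=4\operatorname{Im}z\,/\,|z+i|^{2}. \]
The logarithm of the left side is harmonic, and that of the right side is not. Hence $Q>0$.

\subsection{Moments along a geodesic}
Fix $x\in[0,1]$ and a large integer $n$. For $0\leq j,k\leq n$ put
\[ z_k:=x+ie^{-k},\qquad d_{jk}:=\bigl|F[z_j,z_k]\bigr|\,|z_j-\bar z_k|,\qquad\rho_k:=d_{kk}=2e^{-k}|F'(z_k)|. \]
Below, $C$ and the constants in $\asymp$ depend only on $Q$. For $j\neq k$ we have $d_{jk}\asymp|F(z_j)-F(z_k)|$. Koebe's theorems give $|F(z_{k+1})-F(z_k)|\leq C\rho_k$ and
\begin{equation}\label{koebe}
\rho_0\asymp1,\qquad|F(z_0)|\leq C,\qquad C^{-1}\max(\rho_j,\rho_k)\leq d_{jk}\leq Cn\max_l\rho_l .
\end{equation}
In this notation \eqref{zip} reads
\begin{equation}\label{zip2}
\EE\Bigl[\,\prod_{j,k}d_{jk}^{-2t_jt_k}\prod_j\rho_j^{2Qt_j}\Bigr]=\prod_{j,k}|z_j-\bar z_k|^{-4t_jt_k}\prod_je^{-2Qjt_j},
\end{equation}
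and $|z_j-\bar z_k|\asymp e^{-\min(j,k)}$.

Let $|s|\leq1$. Place charge $Q/4$ at $z_n$, charge $s$ at $z_k$, and charge $-Q/4-s$ at $z_0$. Define
\[ W:=\rho_n^{3Q^2/8}d_{0n}^{Q^2/4},\qquad y_k:=\log\frac{\rho_k^2\,d_{0k}\,d_{0n}}{d_{kn}}. \]
Then \eqref{zip2} becomes
\begin{equation}\label{three}
\EE\Bigl[W\,e^{Qsy_k}\,(d_{0k}^2/\rho_k)^{2s^2}\Bigr]\asymp e^{-Q^2n/4+4s^2k}.
\end{equation}
The charge $Q/4$ was chosen so that the exponent on the right has no term linear in $s$.

\subsection{Change of measure}
Taking $s=0$ gives $\EE W\asymp e^{-Q^2n/4}$. Let $\widetilde\PP$ be the probability measure with density $W/\EE W$. By \eqref{koebe}, $d_{0k}^2/\rho_k$ is bounded below. So \eqref{three} with $s=\pm n^{-1/2}$ and Markov's inequality give
\[ \widetilde\PP\bigl(|y_k|>n^{2/3}\bigr)\leq Ce^{-Qn^{1/6}}. \]
Let $\mathcal E_x$ be the event that $|y_k|\leq n^{2/3}$ for all $0\leq k\leq n$. Then $\widetilde\PP(\mathcal E_x)\geq\frac12$ for large $n$.

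Choose $k$ with $\rho_k$ maximal. By \eqref{koebe}, $e^{y_k}\geq\rho_k^2/(Cn)$. Also $e^{y_n}=\rho_nd_{0n}^2$. So on $\mathcal E_x$, for large $n$, we obtain in turn
\begin{equation}\label{good}
\max_l\rho_l\leq e^{n^{2/3}},\qquad d_{0n}\leq e^{2n^{2/3}},\qquad\rho_n\geq e^{-5n^{2/3}}.
\end{equation}
In particular $W\leq e^{Cn^{2/3}}$ on $\mathcal E_x$, and therefore
\[ \PP(\mathcal E_x)\geq e^{-Q^2n/4-Cn^{2/3}}. \]

\subsection{Area}
Let $B_x$ be the open disc of radius $e^{-n}/2$ about $z_n=x+ie^{-n}$. By the one-quarter theorem, $F(B_x)$ contains the disc of radius $\rho_n/16$ about $F(z_n)$. By \eqref{good}, on $\mathcal E_x$ its spherical area is at least $e^{-Cn^{2/3}}$.

Let $x$ range over the multiples of $e^{-n}$ in $[0,1]$. The sets $F(B_x)$ are disjoint, so their total spherical area is bounded. Taking expectations, $e^{n-Q^2n/4-Cn^{2/3}}$ stays bounded as $n\to\infty$. Hence $Q\geq2$. \qed

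\section{Proof of Theorem \ref{main}: necessity}\label{sec:nec}
Let $\mu$ be a unitarizing measure. By Lemma \ref{definite}, $c\geq1$ and $h>0$.

\subsection{Zooming in at the boundary}
Together with Theorem \ref{barrier}, the next lemma gives $c\geq25$.

\begin{lem}\label{zoom}
There is a random univalent function satisfying \eqref{zip}, where $c=1+6Q^2$.
\end{lem}
\begin{proof}
For $\epsilon>0$ let $\psi(z)=(1+i\epsilon z)/(1-i\epsilon z)$, a M\"obius map $\HH\to\DD$. Let $F_\epsilon$ be $f\circ\psi$, normalized affinely so that $F_\epsilon(i)=0$ and $F_\epsilon'(i)=1$. Univalent functions with this normalization form a compact set. So $F_\epsilon$ converges in law to some $F$ along a sequence $\epsilon\to0$.

Fix $z_j$ and $t_j$ with $\sum t_j=0$. Let $H$ be the integrand in \eqref{zip}, a continuous function on that compact set. Apply \eqref{exact} with $\zeta_j=\psi(z_j)$. As $\epsilon\to0$,
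\[ \psi[z_j,z_k]\sim2i\epsilon,\qquad|1-\zeta_j\bar\zeta_k|\sim2\epsilon|z_j-\bar z_k|. \]
The powers of $2\epsilon$ cancel because $\sum t_j=0$. Using \eqref{points} we get
\[ \int H(F_\epsilon)\,e^{-(Q-2p)Y-(Q+2p)\bar Y}\,d\mu\longrightarrow\prod_{j,k}|z_j-\bar z_k|^{-2t_jt_k}. \]

It remains to show that $Y\to0$ boundedly and almost surely. The hyperbolic distances between the $\zeta_j$ do not depend on $\epsilon$, and $(1-|z|)\,|\del_z\log(f/z)|$ is bounded on $\Sch\times\DD$. So $Y$ is bounded. Every $f\in\Sch$ has a finite nonzero angular limit at almost every point of $\TT$. By rotation invariance, $\mu$-almost every $f$ has one at the point $1$. For such $f$, $Y\to0$.
\end{proof}

From now on $c\geq25$. We shall bound a certain integral from above by M\"obius covariance, and from below by free fields.

\subsection{The upper bound}
For $f\in\Sch$ and $z\in\DD$ put
\[ r:=(1-|z|^2)|f'(z)|,\qquad R:=|f(z)/z|, \]
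and let $d\omega:=(1-|z|^2)^{-2}d^2z$.

\begin{lem}\label{upper}
If $2h<\delta\leq2$ and $q>2$, then $\iint r^\delta R^{-q}\,d\mu\,d\omega<\infty$.
\end{lem}
\begin{proof}
For $-1<x<1$ consider the Koebe transform
\[ f_x(z):=\frac{f\bigl(\frac{z+x}{1+xz}\bigr)-f(x)}{(1-x^2)f'(x)}. \]
The operators $\Phi\mapsto r(x)^{2h}\Phi(f_x)$ on $C(\Sch)$ form a one-parameter group in $\operatorname{artanh}x$. Its generator acts on $\A$ as $\bL_{-1}-\bL_1$. For $\Phi\in\A$, the integral $\int r(x)^{2h}\Phi(f_x)\,d\mu$ is real-analytic in $x$. All its derivatives at $0$ vanish, by invariance. So it equals $\int\Phi\,d\mu$. By density this extends to continuous $\Phi$, and hence to all Borel $\Phi\geq0$.

The pair $(r,R)$ for $f_x$ at $-x$ equals the pair $(1/r,R/r)$ for $f$ at $x$. Using rotation invariance, for each $z\in\DD$ and each Borel $\varphi\geq0$ we obtain
\[ \int\varphi(r,R)\,d\mu=\int\varphi(1/r,R/r)\,r^{2h}\,d\mu . \]
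Put $\theta:=\delta-2h>0$. It follows that
\begin{equation}\label{transport}
\int r^\delta R^{-q}\,d\mu\leq\int_{r\geq1}\bigl(r^\delta+r^{q-\theta}\bigr)R^{-q}\,d\mu .
\end{equation}

Koebe's theorems give $r\leq4R$ and $R\geq\frac14$. So the integrand on the right of \eqref{transport} is at most $Cr^2R^{-q'}$, where $q':=\min(q,2+\theta)>2$. Finally, since $f$ is injective,
\[ \int_\DD r^2R^{-q'}d\omega=\int_\DD|f'|^2R^{-q'}d^2z\leq\int_\CC\max(|w|,\tfrac14)^{-q'}d^2w<\infty.\qedhere \]
\end{proof}

\subsection{Multiplicative chaos}
When $p$ is real, the integrand in \eqref{exact} is not positive. So we need Proposition \ref{pairing} with $p'=p$. The solution is a Dotsenko--Fateev integral \cite{DF84} with a negative number of screening charges, which makes sense as a moment of Gaussian multiplicative chaos.

Let $X$ be the centred Gaussian field on $\TT$ with covariance $-2\log|\xi-\xi'|$. Let $X_\epsilon$ be its convolution with a smooth bump function of width $\epsilon$. We use the following facts; see \cite{RV14} for $b<1$ and \cite{DRSV14,Pow21} for $b=1$.
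\begin{enumerate}[(M1)]
\item For suitable constants $k_\epsilon$, the measures $M_\epsilon:=k_\epsilon e^{bX_\epsilon}|d\xi|$ converge weakly in probability to a finite random measure $M$ without atoms.
\item $M(\TT)$ has finite moments of all negative orders.
\item For $0<\theta<1$ and arcs $I$, one has $\EE M(I)^\theta\leq C_\theta|I|^{bQ\theta-b^2\theta^2}$.
\end{enumerate}

\begin{lem}\label{gmc}
Let $p'=p<0$ and $s:=2p/b$. The series $Z$ of Proposition \ref{pairing} is the Taylor series of
\[ \frac{\EE\bigl(\int e^u\,dM\bigr)^s}{\EE M(\TT)^s},\qquad\text{where}\quad u(\xi):=2b\sum_{k\geq1}\frac{\lambda_k\xi^{-k}+\lambda'_k\xi^k}k . \]
\end{lem}
\begin{proof}
By (M2), this expression is holomorphic in $u\in C(\TT)$ near any real $u$. So it suffices to check the equations when $\lambda'=\bar\lambda$ has finitely many nonzero entries, and then $u$ is real. Put $m_k:=\int\xi^ke^u\,dM$. Note that $|m_k|\leq m_0$.

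The integral over $\TT$ of $\xi\del_\xi(\xi^ne^{u+bX_\epsilon})$ vanishes. Multiply it by $k_\epsilon\varphi(\int e^udM_\epsilon)$, where $\varphi\in C_c^\infty(0,\infty)$, and take expectations. Remove the factor $\xi\del_\xi X_\epsilon$ by Gaussian integration by parts. The covariance $C_\epsilon(\xi,\xi')$ of $X_\epsilon$ is an even function of $\arg(\xi/\xi')$. So there is no diagonal contribution, and symmetrizing gives
\[ \EE\Bigl[\varphi\int(n+\xi\del_\xi u)\,\xi^ne^udM_\epsilon\Bigr]
+b^2\,\EE\Bigl[\varphi'\iint K_\epsilon\,e^{u(\xi)+u(\xi')}dM_\epsilon\,dM_\epsilon\Bigr]=0, \]
where $K_\epsilon:=\frac12(\xi^n-\xi'^n)\,\xi\del_\xi C_\epsilon$.

The kernels $K_\epsilon$ are uniformly bounded. Off the diagonal they converge locally uniformly to
\[ -\frac12(\xi^n-\xi'^n)\frac{\xi+\xi'}{\xi-\xi'}=-\frac{\xi^n+\xi'^n}2-\sum_{0<j<n}\xi^j\xi'^{\,n-j}. \]
Since $M$ has no atoms, (M1) lets us send $\epsilon\to0$. Then (M2) lets us replace $\varphi(m_0)$ by $m_0^{s-1}$, by dominated convergence. The result is
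\begin{equation}\label{SD}
\EE\Bigl[m_0^{s-1}\Bigl(2b\sum_{k\geq1}(\lambda_km_{n-k}-\lambda'_km_{n+k})-nm_n\Bigr)+b^2(s-1)m_0^{s-2}\sum_{0\leq j<n}m_jm_{n-j}\Bigr]=0 .
\end{equation}

Now apply \eqref{ward} to $\EE m_0^s$. Use $k\del_km_j=2bm_{j-k}$, $k\del'_km_j=2bm_{j+k}$, $2p=bs$ and $bQ=1+b^2$. The outcome is $s$ times the left side of \eqref{SD}, so it vanishes. The two remaining equations follow by complex conjugation.
\end{proof}

\subsection{The bound on $h$}
Suppose $h<h_*$. Write $h=\alpha(Q-\alpha)$ with $0<\alpha<b/2$, and take $p=\alpha-Q/2<0$, so that $\lambda_0=Q-\alpha$. For a single charge $t$ at $z$, formula \eqref{points} gives $|\Psi^p_\lambda|^2=|f'(z)|^\delta R^{-q}$, where
\[ \delta:=2t(Q-t),\qquad q:=4t(Q-\alpha-t). \]
At $t=b/2$ we have $\delta=2h_*\leq\frac32$ and $q=2+b(b-2\alpha)>2$. So we may fix $t$ slightly smaller than $b/2$ such that
\[ 2h<\delta\leq2,\qquad q>2,\qquad4t<Q,\qquad2t(Q-2t)<1. \]

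By Lemma \ref{gmc} and \S\ref{sec:points},
\begin{equation}\label{onept}
\int r^\delta R^{-q}\,d\mu=(1-|z|^2)^{2t(Q-2t)}\;\frac{\EE\bigl(\int|1-z\bar\xi|^{-4bt}dM\bigr)^s}{\EE M(\TT)^s}.
\end{equation}
Indeed, both sides are real-analytic on $\DD$ and have the same Taylor series at $0$. Both depend only on $|z|$.

For $0\leq z<1$ we have $|1-z\bar\xi|\geq\frac12|1-\xi|$. Splitting $\TT$ into dyadic arcs and using (M3), for small $\theta>0$ we get
\[ \EE\Bigl(\int|1-\xi|^{-4bt}dM\Bigr)^\theta\leq C\sum_{k\geq0}2^{-kb\theta(Q-4t-b\theta)}<\infty . \]
So this integral is almost surely finite. Since $s<0$, the ratio in \eqref{onept} is bounded below by a positive constant.

Since $2t(Q-2t)<1$, it follows that $\iint r^\delta R^{-q}\,d\mu\,d\omega=\infty$. This contradicts Lemma \ref{upper}. Hence $h\geq h_*$. \qed

\section{Proof of Theorem \ref{main}: existence}\label{sec:ex}
It is enough to treat $c>25$ and $h>h_*(c)$. Indeed, probability measures on $\Sch$ form a weakly compact set, and the $\bL_n$ depend continuously on $(c,h)$. So the set of pairs that have a unitarizing measure is closed.

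\subsection{The SLE loop measure}
Let $\kappa=4b^2<4$. The central charge of $\mathrm{SLE}_\kappa$ is
\[ c_{\mathrm m}=1-6(b-b^{-1})^2=26-c. \]
Let $\nu$ be the $\mathrm{SLE}_\kappa$ loop measure \cite{Zha21}, restricted to loops $\eta$ that separate $0$ from $\infty$. Write the Riemann map onto the interior of $\eta$ as $\phi=\rho f$, with $\rho>0$ and $f\in\Sch$. Let $K$ be the capacity of $\eta$, so that $K/\rho=\capa f(\DD)\geq1$. We use three known facts.
\begin{enumerate}[(S1)]
\item $\nu=\rho^{-1}d\rho\otimes\nu_1(df)$, with $\nu_1$ finite, nonzero and rotation invariant \cite{Zha21,ACSW24}.
\item $\int(\capa f(\DD))^\theta\,d\nu_1<\infty$ for $\theta<1-\kappa/8$. This follows from the formula for the electrical thickness $\log(K/\rho)$ in \cite{ACSW24}.
\item For $n=1,2$, let $X_n$ be the derivative $\del/\del\epsilon$ at $\epsilon=0$, with $\bar\epsilon$ fixed, along the motion $w\mapsto w+\epsilon w^{1-n}$ of $\eta$. Let $G=\Phi(f)\chi(\rho,K)$, with $\Phi\in\A$ and $\chi\in C_c^\infty(\RR_{>0}^2)$. Then
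\[ \int X_1G\,d\nu=0,\qquad\int X_2G\,d\nu=\frac{c_{\mathrm m}}{12}\int\{\phi^{-1},0\}\,G\,d\nu . \]
This is the infinitesimal form of conformal restriction \cite{BJ24,GQW24}.
\end{enumerate}
The condition $h>h_*$ is equivalent to $2-2h<1-\kappa/8$. So by (S2) there is a probability measure $\mu$ proportional to $(\capa f(\DD))^{2-2h}\nu_1$. We show that it is unitarizing.

\subsection{Motions of the loop as doubled vector fields}
The motions in (S3) preserve $K$. Expand
\[ f^{1-n}/f'=\sum_{k\leq n}A_kz^{1-k}. \]
By the classical variational formula, the first variation of $\phi$ is $\epsilon\phi^{1-n}-v\phi'$. Here $v\del_z$ is the vector field tangent to $\TT$ for which this variation is holomorphic, vanishes at $0$, and has real derivative there:
\[ \rho^nv=\sum_{k=1}^n\bigl(\epsilon A_kz^{1-k}-\overline{\epsilon A_k}\,z^{1+k}\bigr)+\tfrac12\bigl(\epsilon A_0-\overline{\epsilon A_0}\bigr)z . \]
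The variation of $\log\rho$ is $\rho^{-n}\operatorname{Re}(\epsilon A_0)$. Comparing with the definition of $D_k$, we get
\begin{equation}\label{X}
\rho^nX_n=-\sum_{k=1}^nA_k\bD_{-k}+\tfrac12A_0\,(\rho\del_\rho-\bD_0),
\end{equation}
where $K$ is treated as a constant. Explicitly, $(A_1,A_0)=(1,-2a_2)$ for $n=1$, and $(A_2,A_1,A_0)=(1,-3a_2,7a_2^2-4a_3)$ for $n=2$.

\subsection{The anomaly}
Apply (S3) to $G=\rho^n\Phi(f)\chi_1(\rho)\chi_2(K/\rho)$, where $\chi_1\geq0$ is nonzero, and integrate over $\rho$ using (S1). The term containing $\chi_1'$ integrates to zero. By (S2) and dominated convergence we may let $\chi_2(y)$ tend to $y^{2-2h}$. In effect, $\rho\del_\rho$ in \eqref{X} is replaced by $n+2h-2$.

Since $\mu$ is rotation invariant and $\deg A_0=n$, we have $\int A_0\bD_0\Phi\,d\mu=-n\int A_0\Phi\,d\mu$. Also $\{\phi^{-1},0\}=-6\rho^{-2}(a_3-a_2^2)$. Altogether,
\begin{equation}\label{ibp}
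\int\sum_{k=1}^nA_k\bD_{-k}\Phi\,d\mu=\int\Bigl((h+n-1)A_0+\delta_{n,2}\,\frac{c_{\mathrm m}}2(a_3-a_2^2)\Bigr)\Phi\,d\mu .
\end{equation}

For $n=1$ this says $\int\bL_{-1}\Phi\,d\mu=0$. Apply that identity to $a_2\Phi$. Since $D_{-1}a_2=3a_3-2a_2^2$, we get
\[ \int a_2\bD_{-1}\Phi\,d\mu=-\int\bigl(3a_3-2a_2^2+2ha_2^2\bigr)\Phi\,d\mu . \]
Substituting into \eqref{ibp} with $n=2$ gives
\[ \int\bD_{-2}\Phi\,d\mu=-\int\Bigl(h(4a_3-a_2^2)+\frac{26-c_{\mathrm m}}2(a_3-a_2^2)\Bigr)\Phi\,d\mu=-\int N_2\Phi\,d\mu . \]
Thus $\int\bL_{-2}\Phi\,d\mu=0$. Complex conjugation gives the same for $\bL_1$ and $\bL_2$. So $\mu$ is unitarizing. \qed

\begin{exmp}
At $(c,h)=(26,1)$ we have $\kappa=8/3$, and $\mu$ comes from Werner's measure on self-avoiding loops. The calculation in Lemma \ref{definite} gives $\int|a_2|^2d\mu=\frac12$ and $\int|a_3|^2d\mu=\frac13$. This agrees with \cite{CP14}.
\end{exmp}

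\appendix
\section{Proof of Lemma \ref{fock}}\label{app}
With $v(z)=z^{n+1}$, the definition of $D_n$ gives
\begin{align*}
D_ng&=\bigl(v(z)\del_z+v(w)\del_w\bigr)g+v[z,w]-R_n[f(z),f(w)],\\
D_n\log f'&=v\,\del_z\log f'+v'-R_n'(f).
\end{align*}
Write $\Lambda:=\log\Psi^p_\lambda$, and note that $\lambda_0(Q-\lambda_0)=h$.

For $n>0$ we have $R_n=0$, so
\[ D_n\Lambda=\sum_{k\geq1}k\lambda_{k+n}\del_k\Lambda-\sum_{j=0}^n\lambda_j\lambda_{n-j}+Q(n+1)\lambda_n . \]
Since $Q-2\lambda_0=2p$, this is the formula for $\F_n^p$.

For $n=-1$, \eqref{R} gives $D_{-1}\Lambda=\sum_{k\geq1}k\lambda_{k-1}\del_k\Lambda-2ha_2$. The last term cancels $N_1$, and we obtain $\F^p_{-1}$.

For $n=-2$, introduce the coefficients of $z$ and $z^2$ in $g(z,w)$:
\[ g_1(w)=\frac1w-\frac1{f(w)},\qquad g_2(w)=\frac1{2w^2}-\frac{a_2}{f(w)}-\frac1{2f(w)^2}. \]
Let $T\varphi:=(\varphi'-\varphi'(0))/z$ and $\beta:=4a_3-a_2^2$. Then \eqref{R} gives
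\begin{align*}
D_{-2}g&=(T_z+T_w)g+g_1(z)g_1(w)-\beta,\\
D_{-2}\log f'&=T\log f'+2a_2g_1-2g_2-\beta .
\end{align*}
Hence
\[ D_{-2}\Lambda=\sum_{k\geq2}k\lambda_{k-2}\del_k\Lambda-\lambda(g_1)^2+2Qa_2\lambda(g_1)-2Q\lambda(g_2)-h\beta . \]
On the other hand,
\[ \del_1\Lambda=2Qa_2-2\lambda(g_1),\qquad\del_1^2\Lambda=-2(a_3-a_2^2),\qquad\del_2\Lambda=Q(3a_3-2a_2^2)-2\lambda(g_2). \]
Eliminating $\lambda(g_1)$ and $\lambda(g_2)$, we find
\[ D_{-2}\Lambda=\sum_{k\geq2}k\lambda_{k-2}\del_k\Lambda+Q\del_2\Lambda-\frac{(\del_1\Lambda)^2+\del_1^2\Lambda}4-\Bigl(h\beta+\frac{1+6Q^2}2(a_3-a_2^2)\Bigr). \]
The last bracket is $N_2$, and $2\lambda_0+Q=2Q-2p$. This gives $\F^p_{-2}$. \qed

\end{document}
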